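\documentclass[12pt,twoside]{amsart}
\usepackage{amssymb,amsmath}

\title[Singular divisors in Fano manifolds]{On K-stability of singular divisors in Fano manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\pr}{\mathbb{P}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Proj}{\operatorname{Proj}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\ini}{\operatorname{in}}
\newcommand{\wt}{\operatorname{wt}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\Gr}{\operatorname{Gr}}
\newcommand{\me}{\widetilde{\alpha}}
\newcommand{\sO}{\mathcal{O}}
\newcommand{\sD}{\mathcal{D}}
\newcommand{\sK}{\mathcal{K}}
\newcommand{\sL}{\mathcal{L}}
\newcommand{\sR}{\mathcal{R}}
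\newcommand{\sV}{\mathcal{V}}
\newcommand{\sX}{\mathcal{X}}
\newcommand{\sY}{\mathcal{Y}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{corollary}[thm]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\newtheorem{remark}[thm]{Remark}

\numberwithin{equation}{section}

\begin{document}

\begin{abstract}
Let $Y$ be a K-semistable Fano manifold and let $X\subset Y$ be a divisor with
$-K_Y\sim_\Q\lambda X$, where $1<\lambda\leq 2$. We prove that $X$ is K-semistable
as soon as its minimal exponent is at least $\lambda$. The singularities of $X$ need not be
isolated, and nothing is assumed about the Picard rank or the automorphisms of $Y$.
K-stability passes from $Y$ to $X$ under the same condition, and so does K-polystability
if $X$ is GIT polystable.
\end{abstract}

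\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}\label{intro_section}

Let $Y$ be a complex Fano manifold of dimension $n+1\geq 2$, and let $X\subset Y$ be an
effective divisor with $-K_Y\sim_\Q\lambda X$ for some $\lambda>1$. If $X$ has rational
singularities, then it is a klt Fano variety. Many families of Fano varieties arise in this
way, and to describe their K-moduli spaces one has to decide which singular members are
K-semistable. This is difficult already for $Y=\pr^{n+1}$ (see \cite[Problem 7]{XZ}).
For cubic hypersurfaces the answer is given by GIT (see \cite{LiuXu, Liu}, and
\cite[\S 1.3]{LX26} for higher dimensions). Singular complete intersections of index one
and large dimension were treated by Liu and Zhuang \cite{LZ21}. Most other results in
arbitrary dimension concern smooth or general members, such as the theorems of Abban and
Zhuang \cite{AZ} and of K.~Liu and H.~Xu \cite{LX26} on smooth hypersurfaces, and the
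theorem of Campo, DeVleming and Duarte Guerreiro \cite{CDG} on general complete
intersections.

For GIT stability in projective space there is a criterion which sees only the
singularities. It uses Saito's \emph{minimal exponent} $\me(X)$, a refinement of the log
canonical threshold which is infinite when $X$ is smooth (see \S\ref{hodge_section}).
Answering a question of Laza, Park proved the following:

\begin{thm}[\cite{Park}]\label{park_thm}
Let $X\subset\pr^{n+1}$ be a hypersurface of degree $d\geq 3$. If $\me(X)\geq(n+2)/d$,
then $X$ is GIT semistable. If the inequality is strict, then $X$ is GIT stable.
\end{thm}

The number $(n+2)/d$ is the $\lambda$ above. It is thus natural to ask whether
$\me(X)\geq\lambda$ makes K-semistability pass from an \emph{arbitrary} Fano manifold $Y$
to $X$. This fails for large $\lambda$: a smooth hyperplane section of $\Gr(2,5)$, for
which $\lambda=5$, is K-unstable \cite{Fjt17}. We show that the answer is affirmative for
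all $\lambda\leq 2$.

We say that $X$ is \emph{GIT polystable} if a section of $-kK_Y$ defining a multiple of
$X$ has closed orbit under the natural action of $\Aut^0(Y)$, and \emph{GIT stable} if in
addition its stabilizer is finite. The stability threshold $\delta$ is recalled in
\S\ref{special_section}.

\begin{thm}\label{main_thm}
Let $Y$ be a Fano manifold of dimension $n+1\geq 2$, and let $X\subset Y$ be an effective
divisor such that
\[
-K_Y\sim_\Q\lambda X,\qquad 1<\lambda\leq 2,\qquad \me(X)\geq\lambda.
\]
Then $X$ is a klt Fano variety, and the following hold.
\begin{enumerate}
\item\label{main1}
If $\delta(X)\leq 1$, then
\[
\frac{n+2}{\delta(Y)}\geq 1+\frac{n+1}{\delta(X)}.
\]
\item\label{main2}
If $Y$ is K-semistable, then so is $X$. If $Y$ is K-stable, then so is $X$.
\item\label{main3}
If $Y$ is K-polystable and $X$ is GIT polystable (resp.\ GIT stable), then $X$ is
K-polystable (resp.\ K-stable).
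\end{enumerate}
\end{thm}

The range $\lambda\leq 2$ contains every case in which $-K_Y\sim(d+1)H$ and $X\in|dH|$.
The condition $\me(X)\geq\lambda$ holds throughout this range if the Hessian of a local
equation of $X$ has rank at least $4$ at each singular point. It allows much worse
singularities when $\lambda$ is close to $1$; see Example \ref{examples}. We also obtain
the exact range of K-semistability of the pairs $(Y,\gamma X)$.

\begin{corollary}\label{pair_corollary}
In the situation of Theorem \ref{main_thm}, assume that $Y$ is K-semistable. For
$\gamma\in[0,1)\cap\Q$, the pair $(Y,\gamma X)$ is K-semistable if and only if
$\gamma\leq 1-\frac{\lambda-1}{n+1}$. Moreover, whenever $X\in|kM|$ for a line bundle $M$,
the corresponding cyclic cover of $Y$ of degree $k$ is K-semistable.
\end{corollary}

The idea of the proof is to extend each special degeneration of $X$ to a degeneration of
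$Y$. This is always possible if the equation of $X$ is given a large weight $t$, but then
the stability of $Y$ says little about $X$. We therefore take the least possible $t$
(\S\ref{extension_section}). The cone over the limit of $Y$ is then a nontrivial
deformation of the cone over the limit of $X$. If $t$ were too large, the birational
description of Hodge ideals due to Musta\c{t}\u{a} and Popa \cite{MP19, MP20} would
produce a vector field trivializing this deformation (\S\ref{hodge_section}). Regarding an
ambient variety as a graded deformation of a cone goes back to Pinkham \cite{Pinkham}, and
the study of deformations through logarithmic forms is in the spirit of Namikawa and
Steenbrink \cite{NS}. The method gives nothing for $\lambda>2$. In particular, it does not
settle the conjecture \cite[Conjecture 1.2]{CDG} on all smooth Fano complete
intersections.

\section{Special degenerations}\label{special_section}

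We work over $\C$ and follow \cite{KM} for singularities of pairs. In this section $V$ is
a klt Fano variety of positive dimension, and $H$ is an ample line bundle on $V$ with
$-K_V\sim aH$, $a\in\Z_{>0}$. We put
\[
R(V):=\bigoplus_{k\geq 0}H^0(V,kH),\qquad \hat V:=\Spec R(V),
\]
and call $k$ the \emph{degree}. The smooth locus of $\hat V$ carries a nowhere vanishing
top form $\Omega_V$, homogeneous of degree $a$.

\begin{definition}\label{S_definition}
Let $v$ be a $\Z$-valued divisorial valuation on $V$, with log discrepancy $A_V(v)$. We
evaluate $v$ on sections by trivializing $H$ at its center.
\begin{enumerate}
\item
The graded ring $\gr_vR(V)$ is a bigraded domain. Its second grading, induced by $v$, is
called the \emph{weight}. All weights are nonnegative.
\item
We let $S(H;v)$ be the limit, as $k\to\infty$, of $\frac1k$ times the average weight of
the degree $k$ part of $\gr_vR(V)$. We put
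\[
S_V(v):=a\cdot S(H;v),\qquad \delta(V):=\inf_v\frac{A_V(v)}{S_V(v)}
\]
(see \cite{BJ}).
\item
Suppose that $\gr_vR(V)$ is finitely generated, and put
\[
\sR:=\bigoplus_{j\in\Z}\{g\in R(V)\mid v(g)\geq j\}\,s^{-j},\qquad \sV:=\Spec\sR,
\]
where $s$ has degree $0$ and weight $-1$. Then $\sV$ is normal, and the fiber of
$s\colon\sV\to\A^1$ over $0$ is $\hat V_0:=\Spec\gr_vR(V)$. Taking $\Proj$ with respect to
the degree gives a normal test configuration of $V$ with integral central fiber $V_0$. We
call $v$ \emph{special} if this test configuration is special, that is, if $V_0$ is a klt
Fano variety.
\end{enumerate}
\end{definition}

We need the following known facts.

\begin{thm}\label{K_thm}
\begin{enumerate}
\item\label{K1}
\textup{(\cite{Fjt19, Li, BJ, LXZ})} The variety $V$ is K-semistable (resp.\ K-stable) if
and only if $\delta(V)\geq 1$ (resp.\ $\delta(V)>1$).
\item\label{K2}
\textup{(\cite{LXZ, BLZ})} If $\delta(V)\leq 1$, then $\delta(V)=A_V(v)/S_V(v)$ for some
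special $v$.
\item\label{K3}
\textup{(\cite[\S 5]{Fjt19})} Every nontrivial special test configuration comes from a
special valuation. If $\gr_vR(V)$ is finitely generated, then the Donaldson--Futaki
invariant of the associated test configuration is a positive multiple of $A_V(v)-S_V(v)$.
\item\label{K4}
\textup{(\cite{LWX})} If $V$ is K-semistable, then it has a special test configuration
with vanishing Donaldson--Futaki invariant and K-polystable central fiber.
\end{enumerate}
\end{thm}

\begin{lemma}\label{cone_lemma}
Assume that $\gr_vR(V)$ is finitely generated, and put $A:=A_V(v)$.
\begin{enumerate}
\item\label{cone1}
The form $s^{-A}\Omega_V\wedge ds$ is regular and nowhere vanishing on the smooth locus of
$\sV$. If $\hat V_0$ is normal, then the relative form $s^{-A}\Omega_V$ restricts to a
nowhere vanishing top form $\Omega_{V,0}$ on the smooth locus of $\hat V_0$, of degree $a$
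and weight $A$.
\item\label{cone2}
If $v$ is special, then $\hat V_0$ is normal and klt.
\item\label{cone3}
If $v$ is special, then every nonzero weight-homogeneous derivation of $\gr_vR(V)$ has
weight at least $-A$.
\end{enumerate}
\end{lemma}

\begin{proof}
There are nonzero elements of weight zero in all large degrees. Hence, near the generic
point of $\hat V_0$, the variety $\sV$ is a $\G_m$-torsor over $\Proj\sR$, and a frame of
$H$ at the center of $v$ is a unit there.

\eqref{cone1} The discrepancy of $V_0$ over $V\times\A^1$ is $A$ by
\cite[Proposition 4.11]{BHJ}. So $\Omega_V\wedge ds$ has order $A$ along $\hat V_0$, and
it has order zero along all other prime divisors. The second assertion follows since
$\sV\to\A^1$ is smooth along the smooth locus of $\hat V_0$.

\eqref{cone2} For $l$ sufficiently divisible, $\hat V_0/\mu_l$ is the cone over $V_0$ with
respect to a multiple of $-K_{V_0}$. It is klt by \cite[Lemma 3.1]{Kollar}. Thus
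$(\sV/\mu_l,\hat V_0/\mu_l)$ is plt by inversion of adjunction. The map
$\sV\to\sV/\mu_l$ is \'etale in codimension one, so $(\sV,\hat V_0)$ is plt too, and the
assertion follows (see \cite[5.20, 5.50, 5.51]{KM}).

\eqref{cone3} Contracting $\Omega_{V,0}$ with a nonzero derivation of weight $w$ gives a
nonzero form of weight $A+w$ on the smooth locus of $\hat V_0$. Since $\hat V_0$ is klt,
this form extends regularly to any resolution $Z\to\hat V_0$ \cite[Theorem 1.4]{GKKP}.
Take $Z$ equivariant for the $\G_m$-action defined by the weight. Every orbit in $Z$ has a
limit, because the weights of $\gr_vR(V)$ are nonnegative and $Z\to\hat V_0$ is proper.
The limit of a general orbit lies in the fixed component whose attracting cell is open, so
$Z$ has homogeneous local coordinates of nonnegative weights at that point. Expanding the
form in these coordinates gives $A+w\geq 0$.
\end{proof}

\section{On extensions of valuations}\label{extension_section}

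From now on, $Y$ is a Fano manifold of dimension $n+1\geq 2$ and $X\subset Y$ is a normal
klt divisor with $-K_Y\sim_\Q\lambda X$, $\lambda>1$. As $\Pic(Y)$ is a lattice, there are
an ample line bundle $H$ and positive integers $d$, $r$ with
\[
X\in|dH|,\qquad -K_Y\sim(d+r)H,\qquad -K_X\sim rH|_X,\qquad \lambda=1+\frac rd.
\]
Let $f\in R(Y)$ be the equation of $X$. By Kodaira vanishing, $R(X)=R(Y)/(f)$. We take for
$\Omega_X$ the residue of $\Omega_Y/f$.

Fix a special valuation $v$ on $X$, and put $A:=A_X(v)$ and $R_0:=\gr_vR(X)$. Choose a
presentation
\[
R_0=P/(\Phi_1,\dots,\Phi_m),\qquad P=\C[z_1,\dots,z_l],
\]
where the $z_i$ and the nonzero $\Phi_j$ are bihomogeneous of positive degree. Let $y$ be
one more variable, of degree $d$. Once a weight is assigned to $y$, the \emph{initial
form} of an element of $P[y]$ means its part of lowest weight.

\begin{definition}\label{admissible_definition}
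A number $t\in\Q_{\geq 0}$ is \emph{admissible} if there is a degree-preserving surjection
$\phi\colon P[y]\to R(Y)$ with the following properties, where $y$ is given the weight
$t$.
\begin{itemize}
\item
We have $\phi(y)=f$, and the initial form of $\phi(z_i)|_X$ in $R_0$ is the class of
$z_i$.
\item
For each $j$, there is $\Psi_j\in\ker\phi$, homogeneous of degree $\deg\Phi_j$, whose
initial form is congruent to $\Phi_j$ modulo $y$.
\end{itemize}
\end{definition}

\begin{lemma}\label{minimum_lemma}
The admissible numbers form a set $[t_0,\infty)\cap\Q$ with $t_0\in\Q_{\geq 0}$.
\end{lemma}

\begin{proof}
Lift the generators of $R_0$ to homogeneous elements of $R(X)$, and then to $R(Y)$. This
defines $\phi$. In each degree, descending induction on $v(g)$ shows that every
$g\in R(X)$ is the image of an element of $P$ whose monomials have weight at least $v(g)$.
In particular, $\phi$ is surjective. For the same reason $\ker\phi$ contains an element
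$\Psi_j=\Phi_j-\Phi_j'-y\Theta_j$, where all monomials of $\Phi'_j\in P$ have weight
greater than $\wt\Phi_j$. So every large $t$ is admissible.

For fixed $\phi$ and $\Psi_j$, the conditions which involve $t$ are the inequalities
\begin{equation}\label{ineq}
\wt(z^\beta)+kt\geq\wt\Phi_j
\end{equation}
for the monomials $z^\beta y^k$ of $\Psi_j$ with $k\geq 1$. Here
$k\leq K:=\max_j\deg\Phi_j$. Thus the least solution $t\geq 0$ lies in
$\frac{1}{K!}\Z_{\geq 0}$, whatever $\phi$ and $\Psi_j$ are, and the infimum is attained.
\end{proof}

Multiplying $v$ by a positive integer multiplies $A$ and $t_0$ by the same integer. So we
may assume that the admissible numbers we use are integers.

\begin{proposition}\label{extension_proposition}
Let $t$ be an admissible positive integer. Then there is a $\Z$-valued divisorial
valuation $u$ on $Y$ with $u(f)=t$ and the following properties.
\begin{enumerate}
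\item\label{ext1}
The ring $T:=\gr_uR(Y)$ is a finitely generated normal domain, and $T/(y)=R_0$, where $y$
is the initial form of $f$.
\item\label{ext2}
We have
\[
A_Y(u)=A+t,\qquad (n+2)\,S(H;u)=(n+1)\,S(H|_X;v)+\frac td.
\]
\item\label{ext3}
If $T$ has a bihomogeneous derivation $D$ with $D(y)=1$, then $t>t_0$.
\end{enumerate}
\end{proposition}

\begin{proof}
\eqref{ext1} Give $R(Y)$ the image under $\phi$ of the weight filtration of $P[y]$. The
associated graded ring is $T=P[y]/\ini(\ker\phi)$, and $T/(y)$ is a quotient of $R_0$. In
degree $k$ we get
\[
\dim T_k\leq\sum_{i\geq 0}\dim(T/(y))_{k-id}\leq\sum_{i\geq 0}\dim R(X)_{k-id}
=\dim R(Y)_k=\dim T_k.
\]
So equality holds throughout, which means that $y$ is a nonzerodivisor and $T/(y)=R_0$.
The ring $R_0$ is a normal domain by Lemma \ref{cone_lemma} \eqref{cone2}, and $T$ is
positively graded by the degree. Hence $T$ is a normal domain.

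It follows that the filtration is given by a valuation $u$ and defines a test
configuration of $Y$ with integral central fiber. The least value of $u$ in each large
degree is $0$, and $u(f)=t>0$. Therefore $u$ is a divisorial valuation on $Y$, evaluated
on sections as in Definition \ref{S_definition} (see \cite[\S 4]{BHJ}).

\eqref{ext2} Let $\sY$ and $\sX$ be the spectra of the Rees algebras of $u$ and $v$, and
put $F:=s^{-t}f\in\sO(\sY)$. The filtration of $R(X)$ by $v$ is the image of the weight
filtration of $P$, as we saw in the proof of Lemma \ref{minimum_lemma}. Together with
\eqref{ext1}, this gives $\sX=\{F=0\}\subset\sY$. At the generic point of $\hat X_0$, the
functions $s$, $F$ form a regular system of parameters of $\sY$. By Lemma
\ref{cone_lemma} \eqref{cone1}, the residue of $s^{-A_Y(u)}\Omega_Y\wedge ds/F$ generates
the canonical sheaf of $\sX$ there. This residue is $\pm s^{t-A_Y(u)}\Omega_X\wedge ds$,
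so $A_Y(u)-t=A$ by the same lemma applied to $X$.

As a bigraded vector space, $T$ is isomorphic to $R_0[y]$. Writing $x=id/k$ for the
summand $y^i(R_0)_{k-id}$ of $T_k$ and letting $k\to\infty$, we find
\[
S(H;u)=(n+1)\int_0^1\Bigl((1-x)\,S(H|_X;v)+\frac{t}{d}\,x\Bigr)(1-x)^n\,dx,
\]
which is the second formula.

\eqref{ext3} The derivation $D$ has degree $-d$, so it is locally nilpotent. The map
$g\mapsto\sum_k(-y)^kD^k(g)/k!$ is a bigraded ring homomorphism $T\to\ker D$, and it
induces a section $R_0\to T$ of $T\to T/(y)$. Choose bihomogeneous elements
$z_i+y\Theta'_i\in P[y]$ representing the images of the $z_i$ under this section. The
substitution $z_i\mapsto z_i+y\Theta'_i$, $y\mapsto y$ is a bigraded automorphism of
$P[y]$. Composing $\phi$ with it does not change $\phi(z_i)|_X$, and afterwards
$\Phi_j\in\ini(\ker\phi)$ for all $j$. We can then choose $\Psi_j$ with initial form
exactly $\Phi_j$. For this choice all the inequalities \eqref{ineq} are strict, so some
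number smaller than $t$ is admissible.
\end{proof}

\section{On Hodge ideals}\label{hodge_section}

Let $h$ be a local equation of a divisor on a smooth variety. Its \emph{minimal exponent}
is the negative of the largest root of $b_h(x)/(x+1)$, where $b_h$ is the Bernstein--Sato
polynomial. It is $\infty$ if there is no root. The minimum over all points of $X$ is
$\me(X)$. By \cite{Saito}, $\me(X)>1$ if and only if $X$ is reduced and has rational
singularities.

We keep the notation of \S\ref{extension_section}, and assume in this section that
\[
\alpha:=\lambda-1=\frac rd\leq 1\qquad\text{and}\qquad\me(X)\geq 1+\alpha.
\]
Our goal is the inequality $\alpha t_0\leq A$.

\begin{definition}\label{log_definition}
Let $W$ be a regular scheme essentially of finite type over $\C$, let $B$ be a reduced
simple normal crossing divisor on $W$, and let $h$ be a regular function which is
invertible outside $B$. A \emph{twisted form} is an expression $h^{-\alpha}\eta$ with
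$\eta$ a rational differential form. It is differentiated by the rule
\[
d(h^{-\alpha}\eta)=h^{-\alpha}\Bigl(d\eta-\alpha\frac{dh}{h}\wedge\eta\Bigr).
\]
The \emph{logarithmic} twisted $p$-forms are the sections of
\[
\sL^p_W:=h^{-\alpha}\cdot\Omega_W^p(\log B)\bigl(-\lceil\alpha\dv h\rceil\bigr).
\]
\end{definition}

If $h$ is replaced by $e^dh$, with $e$ invertible outside $B$, we identify
$(e^dh)^{-\alpha}$ with $e^{-r}h^{-\alpha}$. This changes neither $d$ nor $\sL_W^p$.
Logarithmic twisted forms pull back to logarithmic twisted forms under a dominant morphism
$(W',B')\to(W,B)$ such that $B'$ contains the preimage of $B$.

On $Y$ we use the local equations $h=f/e^d$, where $e$ is a local frame of $H$. With the
above identification, twisted forms make sense globally on $Y$ and on its birational
models. Let $\xi$ be the Euler vector field of the degree. The pull-back of a twisted form
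on $Y$ to the cone $\hat Y$ is $f^{-\alpha}\eta$, where $\eta$ has degree $r$ and
$\iota_\xi\eta=0$. The main example is
\[
\omega:=f^{-1-\alpha}\,\iota_\xi\Omega_Y,
\]
which locally on $Y$ is $h^{-1-\alpha}$ times a generator of $\omega_Y$.

Fix a log resolution $\pi\colon\tilde Y\to Y$ of $(Y,X)$ which is an isomorphism over
$Y\setminus X$, and equip $\tilde Y$ with the divisor $E:=(\pi^*X)_{\mathrm{red}}$. Let
$F_1\sD_Y$ be the sheaf of differential operators of order at most one, and let
$x_0,\dots,x_n$ be local coordinates on $Y$. Consider the complex, in degrees $-1$ and
$0$,
\begin{gather*}
\sK:=\bigl[\,\sL^n_{\tilde Y}\longrightarrow\sL^{n+1}_{\tilde Y}\otimes\pi^*F_1\sD_Y\,\bigr],\\
\eta\longmapsto d\eta\otimes 1+\sum_{a=0}^n(dx_a\wedge\eta)\otimes\partial_{x_a}.
\end{gather*}
The right action $\sigma\cdot\partial=-d(\iota_\partial\sigma)$ of vector fields on top
forms maps the cokernel of $\sK$ to the sheaf of twisted top forms. We use the following
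theorem of Musta\c{t}\u{a} and Popa, in which $I_1(\alpha X)\subset\sO_Y$ is the first
Hodge ideal.

\begin{thm}[{\cite[Theorem 8.1]{MP19}, \cite[Corollary C]{MP20}}]\label{MP_thm}
Let $X$ be a reduced divisor on a smooth variety $Y$, and let $\alpha\in(0,1]\cap\Q$. The
induced map $R^0\pi_*\sK\to h^{-\alpha}\omega_Y(*X)$ is injective, and its image is
$I_1(\alpha X)\cdot h^{-1-\alpha}\omega_Y$. Moreover, $I_1(\alpha X)=\sO_Y$ if and only if
$\me(X)\geq 1+\alpha$.
\end{thm}

It implies that $\omega$ has a primitive modulo logarithmic forms.

\begin{corollary}\label{primitive_corollary}
There are an open cover $\{U_i\}$ of $\tilde Y$ and twisted $n$-forms $\tau_i$, regular on
$U_i\setminus E$, such that
\begin{enumerate}
\item\label{prim1}
$\tau_i-\tau_j$ is logarithmic on $U_i\cap U_j$,
\item\label{prim2}
$\omega-d\tau_i$ is logarithmic on $U_i$, and
\item\label{prim3}
$h^\alpha\tau_i$ is regular at the generic point of the strict transform of $X$, whenever
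this point lies in $U_i$.
\end{enumerate}
\end{corollary}

\begin{proof}
By Theorem \ref{MP_thm}, $\omega$ comes from a global section of $R^0\pi_*\sK$, hence from
a global section of the cokernel of $\sK$. On a small open set $U_i$, represent it by
$\sigma\otimes 1+\sum_a\sigma_a\otimes\partial_{x_a}$ with
$\sigma,\sigma_a\in\sL^{n+1}_{\tilde Y}$, and put
\[
\tau_i:=-\sum_a\iota_{\partial_{x_a}}\sigma_a.
\]
This depends only on the image of the representative in
$\sL^{n+1}_{\tilde Y}\otimes\pi^*T_Y$, and not on the coordinates. We have
$\omega=\sigma+d\tau_i$, which is \eqref{prim2}. Adding the image of
$\eta\in\sL^n_{\tilde Y}$ to the representative changes $\tau_i$ by
$-\sum_a\iota_{\partial_{x_a}}(dx_a\wedge\eta)=-\eta$, which gives \eqref{prim1}. At the
generic point of $X$ we have $\sL^{n+1}_{\tilde Y}=h^{-\alpha}\omega_Y$, which gives
\eqref{prim3}.
\end{proof}

The next lemma is a simple case of the birational invariance of logarithmic de Rham
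complexes, familiar from the work of Esnault and Viehweg. We include the proof.

\begin{lemma}\label{blowup_lemma}
In Definition \ref{log_definition}, assume that $\dim W=2$. Let $\mu\colon W'\to W$ be the
blowup of a point of codimension two lying on $B$, and put
$B':=(\mu^*B)_{\mathrm{red}}$. Then $\mu_*\sL^p_{W'}=\sL^p_W$ and
$R^1\mu_*\sL^p_{W'}=0$ for all $p$.
\end{lemma}

\begin{proof}
The torsion-free sheaf $\mu_*\sL^p_{W'}$ contains the locally free sheaf $\sL_W^p$ and
agrees with it outside the point, so they are equal. Let $C\simeq\pr^1$ be the exceptional
curve. By the theorem on formal functions, it is enough to show that $\sL^p_{W'}|_C$ is an
iterated extension of line bundles of degree at least $-1$. Write
\[
\lceil\alpha\dv\mu^*h\rceil=\mu^*\lceil\alpha\dv h\rceil-\varepsilon C.
\]
If the point is a node of $B$, then $\varepsilon\in\{0,1\}$ and
$\Omega^1_{W'}(\log B')=\mu^*\Omega^1_W(\log B)$, so the claim holds. Otherwise
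$B=\{x=0\}$ locally, and $\varepsilon=0$. Let $w_1,w_2,\dots$ be functions lifting a
transcendence basis of the residue field of the point. Then $dx/x,dw_1,dw_2,\dots$ span a
trivial subbundle of corank one in $\Omega^1_{W'}(\log B')$ near $C$. The quotient has
degree $(K_{W'}+B')\cdot C=-1$ on $C$, so the claim holds again.
\end{proof}

\begin{proposition}\label{bound_proposition}
We have $\alpha t_0\leq A$.
\end{proposition}

\begin{proof}
Suppose that $\alpha t_0>A$. We may assume that $t:=t_0$ is an integer. Take $u$, $T$,
$\sY$ and $F=s^{-t}f$ as in Proposition \ref{extension_proposition} and its proof. We pull
back twisted forms from $Y$ to $\sY$, and we measure the order of a form along
$\hat Y_0=\Spec T$ after passing to relative forms over $\A^1$. With this convention,
\begin{equation}\label{order}
\text{$f^\alpha\sigma$ has order at least $\alpha t$ along $\hat Y_0$}
\end{equation}
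for every twisted form $\sigma$ which is logarithmic at the generic point of $\hat Y_0$.

\medskip
\noindent\textit{Step 1: the leading term of the primitive.}
Let $\tau$ be the pull-back of some $\tau_i$ such that $U_i$ contains the image of the
generic point of $\hat Y_0$. By Lemma \ref{cone_lemma} \eqref{cone1} and Proposition
\ref{extension_proposition} \eqref{ext2}, the form
\[
f^\alpha\omega=s^{A}\,F^{-1}\,\iota_\xi\bigl(s^{-A-t}\Omega_Y\bigr)
\]
has order exactly $A$ along $\hat Y_0$. Since $\omega-d\tau$ is logarithmic and
$\alpha t>A$, it follows from \eqref{order} that $f^\alpha d\tau$ has order $A$ as well.
In particular $\tau\neq 0$. Write $f^\alpha\tau=s^k\eta$, where the relative form $\eta$
has order zero along $\hat Y_0$. As relative forms,
\[
f^\alpha d\tau=s^k\Bigl(d\eta-\alpha\frac{dF}{F}\wedge\eta\Bigr),
\]
so $k\leq A$. The form $f^\alpha\tau$ is pulled back from $\hat Y$, has degree $r$, and is
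killed by $\iota_\xi$. Therefore $\eta_0:=\eta|_{\hat Y_0}$ is a nonzero rational $n$-form
on $\hat Y_0$ of degree $r$ and weight $k$, with $\iota_\xi\eta_0=0$.

\medskip
\noindent\textit{Step 2: $\eta_0$ has no poles.}
Let $p$ be the generic point of a prime divisor of $\hat Y_0$, and put
$W:=\Spec\sO_{\sY,p}$. Since $\hat Y_0$ is normal, $\sY\to\A^1$ is smooth at $p$, and $W$
is regular of dimension two. Since $T/(y)$ is a domain, $B:=\{sF=0\}\subset W$ is a
reduced simple normal crossing divisor. It is the zero set of $f$.

Resolve the rational map $W\dashrightarrow\tilde Y$ by blowing up closed points. We get
$\tilde W\to W$ and a morphism $\psi\colon\tilde W\to\tilde Y$. Let $\tilde B$ be the
reduced preimage of $B$. Locally on $\tilde W$ we have $f=e^d\cdot\psi^*h$, where $e$ is
the pull-back of a frame of $H$. The function $e$ is regular, because a power of it is a
unit times an element of $R(Y)$. Hence $e$ and $\psi^*h$ are invertible outside
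$\tilde B$, and $\psi^*$ preserves logarithmic twisted forms.

By Corollary \ref{primitive_corollary} \eqref{prim1}, the forms $\psi^*(\tau_i-\tau_j)$
are a \v{C}ech cocycle with values in $\sL^n_{\tilde W}$. By Lemma \ref{blowup_lemma},
\[
H^1(\tilde W,\sL^n_{\tilde W})=H^1(W,\sL^n_W)=0.
\]
So there is a twisted $n$-form $\tau'$ such that $\tau'-\psi^*\tau_i$ is logarithmic on
$\psi^{-1}(U_i)$ for every $i$. Consider the relative form $\eta':=s^{-k}f^\alpha\tau'$ on
$W$. It is regular outside $B$. If $F(p)=0$, it is regular at the generic point of
$\{F=0\}$ by Corollary \ref{primitive_corollary} \eqref{prim3}, because $f^\alpha$ times a
logarithmic twisted form is regular there. Finally, $\eta'-\eta$ has order at least
$\alpha t-k>0$ along $\hat Y_0$ by \eqref{order}. Thus $\eta'$ is regular in codimension
one, hence on all of $W$, and it restricts to $\eta_0$. So $\eta_0$ is regular at $p$.

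\medskip
\noindent\textit{Step 3: the vector field.}
By Step 2, $d\eta_0$ is a regular $(n+1)$-form on the smooth locus of the
$(n+2)$-dimensional variety $\hat Y_0$. It is nonzero, since Cartan's formula gives
$\iota_\xi d\eta_0=r\eta_0$. As $T$ is normal, the equation
\[
d\eta_0=\iota_D\Omega_{Y,0}
\]
defines a nonzero derivation $D$ of $T$. It has degree $r-(d+r)=-d$ and weight
$k-(A+t)\leq-t$. In particular, $D(y)$ has degree zero and is a constant.

Assume that $D(y)=0$. Divide $D$ by the largest possible power of $y$ and reduce modulo
$y$. This gives a nonzero homogeneous derivation of $R_0$ of weight at most $-t$. But
$t\geq\alpha t>A$, which contradicts Lemma \ref{cone_lemma} \eqref{cone3}.

Hence we may normalize $D$ so that $D(y)=1$. Then $t>t_0$ by Proposition
\ref{extension_proposition} \eqref{ext3}, contrary to the choice of $t$.
\end{proof}

\section{Proof of Theorem \ref{main_thm}}\label{proof_section}

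Since $\me(X)>1$, the divisor $X$ is reduced with rational singularities. It is Gorenstein
and, being ample, connected. So $X$ is a klt Fano variety, and \S\ref{extension_section}
and \S\ref{hodge_section} apply.

Let $v$ be a special valuation on $X$. After multiplying $v$ by a positive integer, we may
assume that $t:=A/\alpha=dA/r$ is an integer. It is admissible by Lemma
\ref{minimum_lemma} and Proposition \ref{bound_proposition}. Let $u$ be the valuation
given by Proposition \ref{extension_proposition}. Then
\begin{equation}\label{balanced}
A_Y(u)=A+t=\frac{d+r}{r}A=\lambda t,
\end{equation}
and
\[
(n+2)\,S_Y(u)=(d+r)\Bigl((n+1)\frac{S_X(v)}{r}+\frac Ar\Bigr).
\]
Dividing one equation by the other, we obtain
\begin{equation}\label{identity}
(n+2)\frac{S_Y(u)}{A_Y(u)}=1+(n+1)\frac{S_X(v)}{A_X(v)}.
\end{equation}

If $\delta(X)\leq 1$, we can take $v$ computing $\delta(X)$ by Theorem \ref{K_thm}
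\eqref{K2}. Then \eqref{identity} gives assertion \eqref{main1}. In particular,
$\delta(X)<1$ implies $\delta(Y)<1$, and $\delta(X)\leq 1$ implies $\delta(Y)\leq 1$. This
proves \eqref{main2}, by Theorem \ref{K_thm} \eqref{K1}.

Now let $Y$ be K-polystable. Then $X$ is K-semistable. Suppose that $v$ is special and
$A_X(v)=S_X(v)$. By \eqref{identity} and Theorem \ref{K_thm} \eqref{K3}, the test
configuration of $Y$ associated with $u$ has vanishing Donaldson--Futaki invariant, so it
is a product. Thus the filtration by $u$ is split by the weight decomposition of $R(Y)$
for a nontrivial one-parameter subgroup $\zeta$ of $\Aut^0(Y)$. Write
$f=f_t+f_{t+1}+\cdots$ according to this decomposition. By Proposition
\ref{extension_proposition} \eqref{ext1}, the central fiber $X_0$ of $v$ is isomorphic to
$\{f_t=0\}\subset Y$. The section
\[
\theta:=f^{d+r}\,\Omega_Y^{-d}\in H^0(Y,-dK_Y)
\]
defines $(d+r)X$. Its component of lowest weight for the natural action of $\zeta$ is
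$\theta_0:=f_t^{d+r}\Omega_Y^{-d}$, and this weight is $(d+r)t-dA_Y(u)=0$ by
\eqref{balanced}. So $\theta_0$ is the limit of $\theta$ along $\zeta$.

If $X$ is GIT stable, then $\theta$ has no limit along a nontrivial one-parameter
subgroup. Hence there is no such $v$, and $X$ is K-stable by Theorem \ref{K_thm}
\eqref{K1} and \eqref{K2}. If $X$ is GIT polystable, then $\theta_0$ lies in the orbit of
$\theta$, so $X_0\simeq X$. Applying this to the test configuration of Theorem
\ref{K_thm} \eqref{K4}, we see that $X$ is K-polystable. This proves \eqref{main3} and
finishes the proof of Theorem \ref{main_thm}. \qed

\begin{proof}[Proof of Corollary \ref{pair_corollary}]
Put $\gamma_0:=1-\frac{\lambda-1}{n+1}$. Let $\bar C$ be the projective cone over
$(X,\sO_X(X))$, with divisor at infinity $X_\infty$. The pair $(Y,\gamma_0X)$ degenerates
to $(\bar C,\gamma_0X_\infty)$. The latter is K-semistable by
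\cite[Proposition 2.11]{LZ22}, because $X$ is K-semistable. By openness \cite{BLX},
$(Y,\gamma_0X)$ is K-semistable. For each valuation, the difference $A-S$ for
$(Y,\gamma X)$ is an affine function of $\gamma$, so the pair is K-semistable for all
$\gamma\in[0,\gamma_0]$. For the divisor $X$ itself this difference is
$1-\gamma-\frac{\lambda-\gamma}{n+2}$, which is negative if $\gamma>\gamma_0$.

If $X\in|kM|$, then $\lambda k\leq n+2$ by the bound on the Fano index. So $k\leq n+1$ and
$1-\frac1k\leq\gamma_0$. Thus $(Y,(1-\frac1k)X)$ is K-semistable, and so is the cyclic
cover by \cite{Zhuang}.
\end{proof}

\begin{example}\label{examples}
The minimal exponent does not increase under restriction to a smooth subvariety, and it
equals $(n+1)/m$ at an ordinary point of multiplicity $m\geq 2$ (see \cite{MP20}). Hence
it is at least $\rho/2$ at a point where the Hessian has rank $\rho$. It is at least
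$1+\frac{1}{k+1}$ at a threefold point of type $cA_k$, isolated or not, since this is the
value for the surface singularity $A_k$. Theorem \ref{main_thm} gives the following.
\begin{enumerate}
\item
Let $Y$ be a rational homogeneous space with $-K_Y\sim aH$, and let $a/2\leq d<a$. Every
$X\in|dH|$ with $\me(X)\geq a/d$ is K-semistable, and it is K-polystable if it is GIT
polystable.
\item
In particular, a cubic section of a smooth quadric fourfold is K-semistable if each of its
singular points is of type $cA_1$ or $cA_2$ or is an ordinary triple point
($\lambda=4/3$). A divisor of bidegree $(2,2)$ in $\pr^2\times\pr^2$ is K-semistable if
its singular points are of type $cA_1$ ($\lambda=3/2$).
\item
Let $Y$ be a general Fano complete intersection of index $a$ which is neither a linear
space nor a quadric. It is K-stable by \cite[Theorem 1.3]{CDG}. So every section $X$ of
$Y$ by a hypersurface of degree $d$, with $a/2\leq d<a$ and $\me(X)\geq a/d$, is K-stable.
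\end{enumerate}
\end{example}

\begin{remark}
The bound $\me(X)\geq\lambda$ cannot be replaced by $\me(X)\geq\lambda-\epsilon$ for any
fixed $\epsilon>0$. Indeed, for $(n+2)/2\leq d\leq n$, the cone in $\pr^{n+1}$ over a
smooth hypersurface of degree $d$ in $\pr^n$ is a K-unstable klt Fano variety with minimal
exponent $\lambda-1/d$. We do not know whether the bound $\lambda\leq 2$ is optimal. The
example of $\Gr(2,5)$ shows that it cannot be raised to $5$.
\end{remark}

\begin{thebibliography}{GKKP11}

\bibitem[AZ22]{AZ}
H.\ Abban and Z.\ Zhuang, \emph{K-stability of Fano varieties via admissible flags},
Forum Math.\ Pi \textbf{10} (2022), e15.

\bibitem[BHJ17]{BHJ}
S.\ Boucksom, T.\ Hisamoto and M.\ Jonsson, \emph{Uniform K-stability,
Duistermaat--Heckman measures and singularities of pairs}, Ann.\ Inst.\ Fourier
\textbf{67} (2017), 743--841.

\bibitem[BJ20]{BJ}
H.\ Blum and M.\ Jonsson, \emph{Thresholds, valuations, and K-stability},
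Adv.\ Math.\ \textbf{365} (2020), 107062.

\bibitem[BLX22]{BLX}
H.\ Blum, Y.\ Liu and C.\ Xu, \emph{Openness of K-semistability for Fano varieties},
Duke Math.\ J.\ \textbf{171} (2022), 2753--2797.

\bibitem[BLZ22]{BLZ}
H.\ Blum, Y.\ Liu and C.\ Zhou, \emph{Optimal destabilization of K-unstable Fano varieties
via stability thresholds}, Geom.\ Topol.\ \textbf{26} (2022), 2507--2564.

\bibitem[CDG26]{CDG}
L.\ Campo, K.\ DeVleming and T.\ Duarte Guerreiro, \emph{K-stability of complete
intersections}, arXiv:2608.09293.

\bibitem[Fjt17]{Fjt17}
K.\ Fujita, \emph{Examples of K-unstable Fano manifolds with the Picard number $1$},
Proc.\ Edinb.\ Math.\ Soc.\ \textbf{60} (2017), 881--891.

\bibitem[Fjt19]{Fjt19}
K.\ Fujita, \emph{A valuative criterion for uniform K-stability of $\Q$-Fano varieties},
J.\ Reine Angew.\ Math.\ \textbf{751} (2019), 309--338.

\bibitem[GKKP11]{GKKP}
D.\ Greb, S.\ Kebekus, S.\ Kov\'acs and T.\ Peternell, \emph{Differential forms on log
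canonical spaces}, Publ.\ Math.\ Inst.\ Hautes \'Etudes Sci.\ \textbf{114} (2011), 87--169.

\bibitem[KM98]{KM}
J.\ Koll\'ar and S.\ Mori, \emph{Birational geometry of algebraic varieties},
Cambridge Tracts in Math.\ \textbf{134}, Cambridge University Press, 1998.

\bibitem[Kol13]{Kollar}
J.\ Koll\'ar, \emph{Singularities of the minimal model program},
Cambridge Tracts in Math.\ \textbf{200}, Cambridge University Press, 2013.

\bibitem[Li17]{Li}
C.\ Li, \emph{K-semistability is equivariant volume minimization},
Duke Math.\ J.\ \textbf{166} (2017), 3147--3218.

\bibitem[Liu22]{Liu}
Y.\ Liu, \emph{K-stability of cubic fourfolds},
J.\ Reine Angew.\ Math.\ \textbf{786} (2022), 55--77.

\bibitem[LWX21]{LWX}
C.\ Li, X.\ Wang and C.\ Xu, \emph{Algebraicity of the metric tangent cones and
equivariant K-stability}, J.\ Amer.\ Math.\ Soc.\ \textbf{34} (2021), 1175--1214.

\bibitem[LX19]{LiuXu}
Y.\ Liu and C.\ Xu, \emph{K-stability of cubic threefolds},
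Duke Math.\ J.\ \textbf{168} (2019), 2029--2073.

\bibitem[LX26]{LX26}
K.\ Liu and H.\ Xu, \emph{K\"ahler--Einstein metrics on quartic hypersurfaces},
arXiv:2611.38927.

\bibitem[LXZ22]{LXZ}
Y.\ Liu, C.\ Xu and Z.\ Zhuang, \emph{Finite generation for valuations computing stability
thresholds and applications to K-stability}, Ann.\ of Math.\ \textbf{196} (2022), 507--566.

\bibitem[LZ21]{LZ21}
Y.\ Liu and Z.\ Zhuang, \emph{Birational superrigidity and K-stability of singular Fano
complete intersections}, Int.\ Math.\ Res.\ Not.\ (2021), no.\ 1.

\bibitem[LZ22]{LZ22}
Y.\ Liu and Z.\ Zhuang, \emph{On the sharpness of Tian's criterion for K-stability},
Nagoya Math.\ J.\ \textbf{245} (2022), 41--73.

\bibitem[MP19]{MP19}
M.\ Musta\c{t}\u{a} and M.\ Popa, \emph{Hodge ideals for $\Q$-divisors: birational
approach}, J.\ \'Ec.\ polytech.\ Math.\ \textbf{6} (2019), 283--328.

\bibitem[MP20]{MP20}
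M.\ Musta\c{t}\u{a} and M.\ Popa, \emph{Hodge ideals for $\Q$-divisors, $V$-filtration,
and minimal exponent}, Forum Math.\ Sigma \textbf{8} (2020), e19.

\bibitem[NS95]{NS}
Y.\ Namikawa and J.\ H.\ M.\ Steenbrink, \emph{Global smoothing of Calabi--Yau
threefolds}, Invent.\ Math.\ \textbf{122} (1995), 403--419.

\bibitem[Par25]{Park}
S.\ G.\ Park, \emph{The GIT stability and Hodge structures of hypersurfaces via minimal
exponent}, preprint, 2025.

\bibitem[Pin74]{Pinkham}
H.\ Pinkham, \emph{Deformations of algebraic varieties with $\G_m$ action},
Ast\'erisque \textbf{20} (1974).

\bibitem[Sai93]{Saito}
M.\ Saito, \emph{On $b$-function, spectrum and rational singularity},
Math.\ Ann.\ \textbf{295} (1993), 51--74.

\bibitem[XZ26]{XZ}
C.\ Xu and Z.\ Zhuang, \emph{Open problems in K-stability of Fano varieties},
arXiv:2601.15576.

\bibitem[Zhu21]{Zhuang}
Z.\ Zhuang, \emph{Optimal destabilizing centers and equivariant K-stability},
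Invent.\ Math.\ \textbf{226} (2021), 195--223.

\end{thebibliography}
\end{document}
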